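\documentclass[a4paper,12pt]{amsart}

\usepackage{enumerate,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\U}{{\mathcal U}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\begin{document}

\title[Smooth strictly ergodic models]{Smooth strictly ergodic models on Euclidean spaces for infinite measure-preserving systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge4$. We prove that every ergodic automorphism of a non-atomic, infinite Lebesgue space is isomorphic to a minimal $C^\infty$ diffeomorphism of $\R^n$ whose invariant Radon measures are exactly the multiples of Lebesgue measure. The same proof realizes every ergodic automorphism of a non-atomic Lebesgue probability space, whatever its entropy, as a minimal, uniquely ergodic, volume-preserving $C^\infty$ diffeomorphism of the open cube $(0,1)^n$. Both results also hold on the once-punctured torus of any dimension at least three.
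\end{abstract}

\maketitle

\section{Introduction}

This paper is about how regular a strictly ergodic model of an arbitrary ergodic system can be. By the theorem of R.~I.~Jewett \cite{Jewett} and W.~Krieger \cite{Krieger}, every ergodic automorphism of a non-atomic Lebesgue probability space has a minimal, uniquely ergodic model on a Cantor set. B.~Weiss \cite{Weiss} extended the theorem to factor maps. H.~Yuasa \cite{Y1,Y2} proved the counterparts of both results for infinite measures. His models act minimally on a locally compact Cantor set and have only one invariant Radon measure up to scaling.

Much less is known when the model must act on a manifold. D.~Lind and J.-P.~Thouvenot \cite{LT} realized ergodic systems of finite entropy by area-preserving homeomorphisms of the two-torus. F.~B\'eguin, S.~Crovisier and F.~Le~Roux \cite{BCL} obtained strictly ergodic homeomorphisms of the two-torus for the systems with an irrational eigenvalue. No general smooth model theorem can hold on compact manifolds. Infinite entropy is excluded by A.~G.~Kushnirenko \cite{Kush}, and a system of zero entropy with no smooth volume-preserving model is constructed in \cite{OAI}. These obstructions disappear without compactness: P.~Arnoux, D.~S.~Ornstein and B.~Weiss \cite{AOW} represented every ergodic flow as a smooth flow on an open surface built from the flow.

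On Euclidean space, however, even minimality is hard to achieve. The question goes back to S.~Ulam's Problem~115 in the Scottish Book. The plane has no minimal homeomorphism, even after finitely many points are removed \cite{LY}, and $\R^3$ has none that reverses orientation \cite{HLR}. A solution of Ulam's problem is announced in the recent preprint \cite{Ulam115}. We do not use that work, and we claim no priority for the existence of minimal maps as such.

We show that smoothness, minimality, uniqueness of the invariant Radon measure and the topology of $\R^n$, imposed together, put no restriction on the measurable dynamics. Theorem~\ref{main} contains the following statement. {\em For every $n\ge4$, every ergodic, infinite measure-preserving system is isomorphic to a minimal $C^\infty$ diffeomorphism of $\R^n$ which preserves Lebesgue measure and, up to scaling, no other Radon measure.} Thus the locally compact Cantor set in \cite{Y1} can be replaced with $\R^4$, and the homeomorphism with a volume-preserving diffeomorphism. The theorem covers finite measures as well. It gives a smooth Jewett--Krieger theorem on the open cube, with no hypothesis on entropy. In dimension three it provides models on the punctured torus. We have not settled the case of $\R^3$, the only Euclidean space left undecided.

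The part of the uniform partitions of \cite{Y1} is played here by the {\em uniform flux forms} of Definition~\ref{uniform}. Such a form describes a divergence-free flow, up to time change, whose orbits are all equidistributed and which is approximated by single flow boxes. Proposition~\ref{euclid} constructs one on $\R^n$. We change the topology of a closed manifold by inserting a plug into a strictly ergodic flow, and then shrink the plug infinitely often by modifications made closer and closer to infinity. Lemma~\ref{step} rearranges a uniform flow so that its time-one map imitates a tower of the given system and remains equidistributed along {\em every} orbit. The map is changed only finitely often on each compact set, so no estimates on derivatives are needed.

Several ingredients are borrowed. Successive conjugations come from D.~V.~Anosov and A.~B.~Katok \cite{AK}, and their use to control all orbits from A.~Fathi and M.~Herman \cite{FH}. Plugs come from F.~W.~Wilson \cite{Wilson}, and stopping a linear flow at a point from J.~C.~Oxtoby \cite{Oxtoby}. We copy names onto columns as in \cite{Weiss,Y1,BCL}, and we match names after deleting a few letters as in the theory of Kakutani equivalence \cite{ORW}.

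\section{Columns of flux forms}

In this section, we fix terminology and collect standard facts about volume forms.

A {\em system} $(Y,\nu,T)$ is an ergodic, invertible, measure-preserving transformation of a non-atomic, $\sigma$-finite Lebesgue space. The measure may be finite or infinite, and null sets of $Y$ are ignored. Every system is conservative and aperiodic. If $0<\nu(B)<\infty$, then the return time $r_B$ is finite and the induced transformation on $B$ is ergodic; see \cite[Chapter~1]{Aa}.

Manifolds are oriented, and manifolds, forms and diffeomorphisms are of class $C^\infty$. A {\em cube} in a manifold is a smoothly embedded closed cube of the same dimension. A {\em deformation} of a manifold is the end of an isotopy which starts at the identity and has compact support in the interior.

\begin{lemma}\label{moser}
Let $O$ be a connected manifold of dimension at least two, with a volume form $v$ of finite total volume.
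\begin{enumerate}
\item\label{m1} $O$ contains cubes and smooth balls of volume arbitrarily close to $v(O)$.
\item\label{m2} A volume-preserving deformation is the end of a compactly supported isotopy of volume-preserving maps.
\item\label{m3} Let $F_1,\dots,F_k\subset\Int O$ be disjoint, compact, connected smooth domains with connected complement. Let $a_0$ be a deformation with $v(a_0F_i)=v(F_i)$ for all $i$. Then there is a volume-preserving deformation $a$ such that $a_0^{-1}a$ is isotopic to the identity through maps preserving each $F_i$. If $a_0$ preserves $v$ near $O\setminus\bigcup_i\Int F_i$, we may take $a=a_0$ near that set.
\item\label{m4} Let finitely many disjoint cubes in $\Int O$ each be assigned to one of finitely many disjoint, connected open sets $O_\lambda$. If the cubes assigned to $O_\lambda$ have total volume less than $v(O_\lambda)$ for every $\lambda$, then a volume-preserving deformation carries every cube into its set.
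\end{enumerate}
\end{lemma}

\begin{proof}
For \eqref{m1}, join finitely many disjoint small balls by thin tubes. For \eqref{m2}, apply Moser's argument \cite{Moser} with a parameter to the pull-backs of $v$ along the isotopy. For \eqref{m3}, first make $a_0^*v$ agree with $v$ near each $\partial F_i$ by reparametrizing a collar. Then apply Moser's argument separately in each $F_i$ and in the complement. For \eqref{m4}, enclose the cubes in slightly larger disjoint balls, and use \eqref{m1} to choose disjoint target balls of the same volumes. The disc theorem gives a deformation carrying each ball onto its target, and \eqref{m3} applies.
\end{proof}

A {\em flux form} on an $n$-manifold is a closed $(n-1)$-form $\iota$. Together with a volume form $\omega$, it determines a vector field $\xi$ by $i_\xi\omega=\iota$, and $\xi$ preserves $\omega$. We write $dt$ for time along its orbits. Multiplying $\omega$ by a positive function multiplies $dt$ by the same function and leaves the oriented orbits unchanged. We call this a {\em time change}. On a transversal $\Sigma$, the form $\iota$ restricts to a volume form, the {\em flux}, whose total mass is denoted by $|\Sigma|$. Sliding along orbits preserves the flux.

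A {\em flow box} over a compact transversal $\Sigma$ is an embedded copy of $\Sigma\times[0,1]$ whose vertical segments are positively oriented orbit segments. These segments are its {\em fibers}, and its bottom and top are its {\em ends}. A {\em column} is a flow box $P$ over a cube, and $|P|$ denotes the flux of its bottom. An orbit {\em crosses} $P$ each time it runs along a fiber.

Let $a$ be a flux-preserving deformation of $\Sigma$. Choose an isotopy $a_\tau$ as in Lemma~\ref{moser}\eqref{m2}, constant near $\tau=0$ and $\tau=1$, and push $\iota$ forward on the flow box by $(z,\tau)\mapsto(a_\tau z,\tau)$. The new flux form equals $\iota$ near the boundary of the box, and its orbit entering at $z$ leaves at $a(z)$. We say that $a$ has been {\em inserted} in the box.

\section{Criteria for strict ergodicity}

Let $M$ be a connected, non-compact manifold without boundary. As in \cite{Y2}, a homeomorphism of $M$ is {\em strictly ergodic} if every two-sided orbit is dense and there is a unique invariant Radon measure up to scaling. A {\em section} of an orbit is a finite set of consecutive points of it.

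\begin{lemma}\label{criterion}
Let a homeomorphism $f$ of $M$ preserve a Radon measure $\mu$ of full support. Suppose that no half-orbit is relatively compact. Suppose also that for each $u\in C_c(M)$ with $\mu(u)<0$, there is a compact set $C\supset\supp u$ such that $u$ has a non-positive sum over every maximal section contained in $C$. Then $f$ is strictly ergodic.
\end{lemma}

\begin{proof}
The set $C$ is the disjoint union of its maximal sections, which start at the points of $C\setminus fC$. If $\rho$ is an invariant Radon measure, then $\rho(u)$ is the integral over $C\setminus fC$ of the sums of $u$ along these sections. Hence $\mu(u)<0$ implies $\rho(u)\le0$. By approximation, $\mu(u)=0$ implies $\rho(u)=0$, so $\rho$ is a multiple of $\mu$.

Let $O$ be a nonempty open set and $x\notin O$. Choose $u_1,u_2\ge0$ in $C_c(M)$ with $u_1(x)>0$, $\supp u_2\subset O$ and $\mu(u_1)<\mu(u_2)$. The hypothesis for $u_1-u_2$ shows that the orbit of $x$ meets $O$.
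\end{proof}

\begin{definition}\label{uniform}
A nowhere vanishing flux form $\iota$ on $M$ is {\em uniform} if the following hold for a volume form $\omega$.
\begin{enumerate}
\item[(U1)] No half-orbit is relatively compact.
\item[(U2)] If $u\in C_c(M)$ and $\int u\,\omega<0$, then there is a compact set $C$ such that $\int_\gamma u\,dt\le0$ for every orbit segment $\gamma$ with both endpoints outside $C$.
\item[(U3)] Given a compact set $K$, a number $\epsilon>0$ and finitely many $u\in C_c(M)$, there is a column $Q$ with $|Q|<\epsilon$ and with ends outside $K$ such that, for each of these $u$ and every fiber $\gamma$ of $Q$,
\[
\left|\,|Q|\int_\gamma u\,dt-\int_Mu\,\omega\right|<\epsilon .
\]
\end{enumerate}
\end{definition}

A time change multiplies $u\,dt$ and $u\,\omega$ by the same function. Therefore uniformity does not depend on $\omega$, and it is preserved by diffeomorphisms.

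Fix a countable set $\U=\{u_1,u_2,\dots\}\subset C_c(M)$ such that each $u\in C_c(M)$ is a uniform limit from above of members of $\U$ supported in a common compact set. It suffices to check (U2), (U3) and the hypothesis of Lemma~\ref{criterion} on $\U$.

\begin{proposition}\label{torus}
For $n\ge3$, the torus $\T^n$ with one point removed carries a uniform flux form.
\end{proposition}

\begin{proof}
Let $q_1,\dots,q_{n-1}$ be distinct primes and $\alpha_0=(a_i/q_i)_i$ with $0<a_i<q_i$. The translates of $\prod_i[0,1/q_i)$ by the first $q_1\cdots q_{n-1}$ multiples of $\alpha_0$ tile $\T^{n-1}$. For $\alpha$ near $\alpha_0$, the corresponding translates of a slightly smaller closed box are disjoint. Such $\alpha_0$, with all $q_i$ larger than any given bound, are dense. By Baire's theorem, some translation has a strictly ergodic suspension flow with columns of constant height, of volume arbitrarily close to one, over cubes of arbitrarily small diameter.

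Remove a point $x_0$ from this linear flow on $\T^n$. Minimality gives (U1). A segment with both endpoints very near $x_0$ either misses $\supp u$ or is very long, so unique ergodicity gives (U2). Translate one of the above columns so that it misses $x_0$. By minimality, cutting off a stretch of bounded duration at each end puts both ends in a prescribed neighborhood of $x_0$. Unique ergodicity then gives (U3).
\end{proof}

\section{Uniform flux forms on Euclidean spaces}

Throughout this section $n\ge4$. Write $n=m+j$ with $m$ even and $j\in\{0,1\}$, and put $d=m-2\ge2$. We understand $\T^0$ to be a point. A flow $\varphi$ on a closed manifold is {\em rigid} if $\varphi_L$ converges uniformly to the identity along some sequence $L\to\infty$.

\begin{lemma}\label{base}
There is a strictly ergodic, rigid, volume-preserving flow $\varphi$ on $X=X_0\times\T^j$, where $X_0=S^{m-1}\times S^1$, which is the product of a flow on $X_0$ and a rotation flow. Moreover, $X_0$ contains a circle $\Gamma_0$, isotopic to the factor $S^1$, which is nowhere tangent to the flow and meets each orbit at most once.
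\end{lemma}

\begin{proof}
Let $\mathcal A$ be the closure, in the diffeomorphism group of $S^{m-1}$, of the set of conjugates of Hopf rotations by volume-preserving diffeomorphisms. By B.~Fayad and A.~Katok \cite[Theorem~1]{FK}, every Hopf rotation is a limit of uniquely ergodic members of $\mathcal A$; see also \cite{FH}. Hence the uniquely ergodic maps form a dense $G_\delta$ subset of $\mathcal A$. They are minimal, because volume has full support. Periodic maps are dense in $\mathcal A$, so a generic member also has a sequence of powers tending to the identity.

The suspension of a map with both properties is a strictly ergodic, rigid flow. It acts on $S^{m-1}\times S^1$, since the map is isotopic to the identity. Its product with a rotation flow is strictly ergodic for all but countably many speeds, and rigid for a residual set of speeds. The last assertion holds for a generic circle by transversality, because $1+1+1<m$.
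\end{proof}

Give $X$ volume one, and let $\iota_X$ be the flux form of $\varphi$. Put $\Gamma=\Gamma_0\times\T^j$ and
\[
\Sigma_r=S^1\times D_r\times\T^j,
\]
where $D_r\subset\R^d$ is the closed ball of radius $r$. Thicken $\Gamma_0$ to a transversal in $X_0$ and multiply by $\T^j$. In this way we regard $\Sigma_2$ as a transversal in $X$ with $\Sigma_0=\Gamma$.

\begin{lemma}\label{bigcolumn}
Let $O\subset X$ be a nonempty open set and $t_0,\epsilon>0$. For arbitrarily large $L$, there is a column of constant height $L$ and volume greater than $1-\epsilon$ which has its ends in $O$ and misses $\varphi_{[-t_0,t_0]}\Gamma$.
\end{lemma}

\begin{proof}
Take a closed transversal disc $\Delta\subset O$, and $t_1$ such that every segment of duration $t_1$ meets $\Int\Delta$. By rigidity, choose $L$ much larger than $t_1/\epsilon$ with $\varphi_L\Delta\subset O$. Call $F\subset\Int\Delta$ {\em free} if no segment of duration in $(0,L]$ has both endpoints in $F$. A compact free set has a free neighborhood.

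Choose a small disc in $\Delta$ whose return time is much larger than $L/\epsilon$. On each excursion from this disc, mark the initial point. Then repeatedly mark the first visit to $\Int\Delta$ occurring more than $L$ after the previous mark. Discard a mark within time $L$ of the end of the excursion. The marks form a measurable free set of flux greater than $(1-\epsilon)/L$. Pass to a compact subset and then to a neighborhood of it. We obtain finitely many disjoint closed discs whose union is free and has flux greater than $(1-\epsilon)/L$.

Let $\alpha\subset\Int\Delta$ be an arc meeting the interior of every one of these discs. Since $m\ge4$, a generic such arc meets each orbit at most once and misses the orbits of $\Gamma$. Put
\[
\Xi=\Delta\cap\Bigl(\bigcup_{0<|t|\le L}\varphi_t\alpha\ \cup\bigcup_{|t|\le L+t_0}\varphi_t\Gamma\Bigr).
\]
This closed set misses $\alpha$ and lies in finitely many submanifolds of $\Delta$ of codimension at least two. Hence each disc contains a compact connected set of almost full flux which misses $\Xi$ and meets $\alpha$. The union of these sets with $\alpha$ is compact, connected and free, and it misses $\Xi$. So it has a connected free neighborhood missing $\Xi$. Lemma~\ref{moser}\eqref{m1}, applied to this neighborhood, gives the bottom of the column.
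\end{proof}

We next describe the set of orbits that the plug will stop. Fix $\theta_0\in S^1$ and a unit vector $w\in\R^d$. In $S^1\times D_1$, put
\[
R=S^1\times\{tw\mid0\le t\le1\},\qquad S_1=S^1\times\{0\},\qquad S_2=\{\theta_0\}\times\partial D_1 .
\]
If $j=0$, let $A^1=R\cup S_2$. If $j=1$, choose a small closed ball $B$, with center $x$, in the interior of $S^1\times D_1$ and disjoint from $R\cup S_2$. Choose an arc $\alpha$ in that interior from $x$ to an interior point of $R$, radial in $B$ and meeting $R$ only at its endpoint, where it is not tangent to $R$. Let
\[
A^1=\bigl((R\cup S_2\cup\alpha)\times\T^1\bigr)\cup\bigl(\partial B\times\{0\}\bigr).
\]
In both cases $A^1$ is a compact null subset of $\Sigma_1$ which does not separate $\Sigma_2$. It contains $\Theta\times\T^j$, where $\Theta=(S^1\times\{w\})\cup S_2$. The complement of $\Theta$ in $S^1\times\partial D_1$ is an open cell.

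Let $A^\rho\subset\Sigma_\rho$ be obtained from $A^1$ by scaling the factor $D_1$. A subset of $\Int\Sigma_r$ is {\em standard} if it is the image of $A^{r/2}$ under a deformation of $\Sigma_r$.

\begin{definition}
Let $Z\subset S^n$ be compact. A {\em plug around $Z$} consists of a flux form $\iota$ on $S^n$, a compact domain with corners $W\subset S^n$, and the following data.
\begin{enumerate}
\item A flow box $\Omega\subset X$, made of orbit segments through the points of some $\Sigma_r$, with $\Gamma\subset\Int\Omega$.
\item A diffeomorphism $e:S^n\setminus W\to X\setminus\Omega$ which extends across the boundaries, with $e^*\iota_X=\iota$ for the extension. It gives $W$ a bottom and a top, called its {\em ends}, both identified with $\Sigma_r$.
\item A smooth function $h:W\to[-1,1]$, equal to $-1$ on the bottom and $1$ on the top, with positive derivative along the orbits wherever $\iota\ne0$.
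\end{enumerate}
We require that $Z\subset h^{-1}(0)\cap\Int W$ and that all zeros of $\iota$ lie in $Z$. We also require that the {\em shadow} $A\subset\Sigma_r$ be standard. Here $A$ is the set of points of the bottom whose orbits in $W$ do not reach $h^{-1}(0)\setminus Z$.
\end{definition}

All zeros lie on the level $h=0$, so every orbit through $h^{-1}(0)\setminus Z$ runs from the bottom of $W$ to its top. This gives a flux-preserving embedding $\beta:\Sigma_r\setminus A\to\Sigma_r$ which is the identity near $\partial\Sigma_r$.

\begin{lemma}\label{plug}
There is a plug around a compact set $Z\subset S^n$ whose complement is diffeomorphic to $\R^n$.
\end{lemma}

\begin{proof}
Suppose first that $j=0$. Let $W$ be the trace of the simultaneous surgeries of $\Sigma_2$ along $S_1$ and $S_2$, with their product framings. Build it as in \cite[Section~3]{Milnor}, with a Morse function $h$ whose two critical points, of indices $2$ and $d$, lie on the level $0$. In a handle of index $k$, use
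\[
h=-|x|^2+|y|^2,\qquad \xi=\bigl(-x/k,\ y/(m-k)\bigr),\qquad (x,y)\in\R^k\times\R^{m-k}.
\]
The field $\xi$ is divergence-free. Give the bottom a volume form which agrees near $S_1$ and $S_2$ with the flux of these fields. Taking the handles thin, we may assume that it agrees with the flux of $\iota_X$ near $\partial\Sigma_2$ and has the same total mass. Transport along the orbits extends the flux forms of the handles to a flux form on $W$, which vanishes only at the critical points.

After the first surgery, $S_2$ is parallel to the belt sphere of the first handle. The second handle is therefore dual to the first, and $W$ is the double of the first handle. Thus the top is again $\Sigma_2$, and $W\cong D^2\times S^d$, with boundary $S^1\times S^d=\partial(\Sigma_2\times[-1,1])$. By Moser's theorem, we may change the identifications of both ends with $\Sigma_2$ by deformations so that they preserve the flux. Now glue $W$ into $X$ in place of a flow box $\Omega$ over $\Sigma_2$. This is a surgery of $S^{m-1}\times S^1$ along its circle factor, and the result is $S^m$.

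Slide the annulus $R$ along the orbits to the level $0$, sending a point of an attaching sphere to the corresponding critical point. Let $Z$ be the image. The shadow is $R\cup S_2$, up to the deformation used in gluing, so it is standard. The set $Z\cong R/S_1$ is a disc which is smooth except at the critical points. In the coordinates of the handles, it is the cone over a round circle at one of them and the cone over a round arc at the other. Straighten these cones by a homeomorphism which is smooth away from their vertices. Then $Z$ becomes a smooth disc, whose complement is $\R^m$.

Suppose now that $j=1$. Multiply the preceding construction by $\T^1$, and denote its disc by $Z_0$. This turns $X$ into $S^m\times\T^1$. The part of $W\times\T^1$ over $B\times\T^1$ is a flow box. In this box, attach the same kind of pair of handles, now in dimension $n$, along $\{x\}\times\T^1$ and $\partial B\times\{0\}$, again with critical points on the level $0$. Choose the fluxes and glue as before. This is a surgery of $S^m\times\T^1$ along its circle factor, so it yields $S^n$.

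Let $Z$ be the image of $(R\cup\alpha)\times\T^1$ on the level $0$. It contains all zeros, and its shadow is $A^1$ up to a deformation. It consists of $Z_0\times\T^1$ and a disc attached along a circle $\{\mathrm{pt}\}\times\T^1$. After the cones are straightened, $Z$ has arbitrarily small smooth neighborhoods consisting of $D^m\times\T^1$ and a $2$-handle attached along $\{\mathrm{pt}\}\times\T^1$. These neighborhoods are balls. By the disc theorem, $S^n\setminus Z$ is an increasing union of smooth balls, each in the interior of the next, and hence is diffeomorphic to $\R^n$.
\end{proof}

Fix this set $Z$. A change of the flux form of a plug is {\em marginal} if it takes place in $W$, in collars of the ends which may be prescribed as thin as we wish, and if $h$ still increases along the orbits in $W$.

\begin{lemma}\label{shrink}
Let a plug around $Z$ be given, with $\Omega$ a flow box over $\Sigma_r$.
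\begin{enumerate}
\item\label{s1} For each $0<\rho<r$, a marginal change produces a plug for which $\Omega'$ is the part of $\Omega$ over $\Sigma_\rho$, $W'\subset W$, $h'=h|_{W'}$, and $e'=e$ outside $W$.
\item\label{s2} For each open set $V\supset Z$, a marginal change produces a plug whose ends lie in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{s1} Choose a deformation $a_0$ of $\Sigma_r$ with $a_0(A^{\rho/2})=A$. The set $A^{\rho/2}$ is null, and both $\Int\Sigma_\rho\setminus A^{\rho/2}$ and $\Int\Sigma_r\setminus\Sigma_\rho$ are connected. By pushing a finger of $\partial\Sigma_\rho$ into one of these sets, we may change $a_0$ away from $A^{\rho/2}$ so that $|a_0\Sigma_\rho|=|\Sigma_\rho|$. Lemma~\ref{moser}\eqref{m3} gives a flux-preserving deformation $a$ for which $a^{-1}A$ is a standard subset of $\Sigma_\rho$.

The map $\beta a$ is a flux-preserving embedding of a neighborhood of the collar $\Sigma_r\setminus\Int\Sigma_\rho$, and it is the identity near $\partial\Sigma_r$. By uniqueness of collars and Lemma~\ref{moser}\eqref{m3}, it agrees near this collar with a flux-preserving deformation $b$ of $\Sigma_r$. Insert $a$ just above the bottom of $W$ and $b^{-1}$ just below its top, using $h$ as the vertical coordinate.

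Every orbit entering through a neighborhood of the collar now leaves at the point at which it entered. These orbits form a flow box with the same flux and the same ends as the corresponding part of $\Omega$, so $e$ extends over them. Let $W'$ be $W$ without the orbits entering through $\Sigma_r\setminus\Sigma_\rho$. Its shadow is $a^{-1}A$, which is standard.

\eqref{s2} We repeat this construction with a more careful choice of $a$. The compact set $h^{-1}(0)\setminus V$ flows back to a compact subset of $\Sigma_r\setminus A$. Hence $A$ has a neighborhood $G$ such that the orbits entering through $G\setminus A$ meet the level $0$ in $V$.

By rigidity, choose $L$ larger than the duration of every fiber of $\Omega$, with $\varphi_{\pm L}\Gamma\subset\Int\Omega$. Project these two sets to $\Sigma_r$ along the fibers. Since $\Gamma$ meets each orbit at most once, their images are $\Gamma_\pm\times\T^j$, where $\Gamma_+$, $\Gamma_-$ and $\Gamma_0$ are disjoint embedded circles in $S^1\times D_r$. Choose $\rho_0$ so that $\Gamma_\pm$ miss $S^1\times D_{2\rho_0}$.

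Since $d\ge2$, the radial projections of $\Gamma_\pm$ to $S^1\times\partial D_{\rho_0}$ omit a point of the open cell complementary to the scaled copy of $\Theta$. Push away from the ray through that point, and then radially inward. We obtain a deformation which fixes $\Sigma_{\rho_0}$ and brings $\Gamma_\pm\times\T^j$ into any prescribed neighborhood of $A^{\rho_0}$. Compose it with a deformation carrying $A^{\rho_0}$ onto $A$. This gives a deformation $a_0$ with
\[
a_0(A^{\rho_0})=A,\qquad a_0(\Gamma_\pm\times\T^j)\subset G.
\]
After a radial adjustment of $a_0$ near $\Gamma_\pm\times\T^j$, these sets have thin closed tubular neighborhoods $F_\pm$ with $a_0F_\pm\subset G$ and $|a_0F_\pm|=|F_\pm|$.

Choose $\rho<\rho_0$ so small that $\varphi_{\pm L}\Sigma_\rho$ lies in the part of $\Omega$ over $F_\pm$, and that the orbits of $\Sigma_\rho$, followed through both of these passages of $\Omega$, form a flow box. Precomposing $a_0$ with a radial map supported in $\Sigma_{2\rho_0}$, we get $a_0(A^{\rho/2})=A$. The sets $F_\pm$ do not separate $\Int\Sigma_r\setminus\Sigma_\rho$. So the construction in \eqref{s1} can be carried out with $aF_\pm=a_0F_\pm$.

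Now prolong the fibers of $\Omega'$ forward and backward to the two passages just mentioned. The corresponding orbits in $S^n$ enter $W$ through $F_\pm$, and hence meet the level $0$ in $V$. Stop them there, and add the two resulting flow boxes to $W'$ and to $\Omega'$. Extending and reparametrizing $h'$ gives the required plug.
\end{proof}

\begin{proposition}\label{euclid}
For $n\ge4$, the space $\R^n$ carries a uniform flux form.
\end{proposition}

\begin{proof}
Let $M=S^n\setminus Z$, and fix a volume form $\omega$ on $S^n$. We construct open sets $V_k$, shrinking to $Z$, and plugs with flux forms $\iota_k$ and with ends in $V_k$, such that $\iota_{k+1}=\iota_k$ outside $V_k$. Start with $V_1=S^n$ and Lemma~\ref{plug}. Suppose that the $k$-th plug $(W,\Omega,e,h)$ is given. Put $K=S^n\setminus V_k$ and $\epsilon=1/k$. Let $u$ range over those of $u_1,\dots,u_k\in\U$ which are supported in $K$. All changes below are marginal and are made in $V_k$.

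{\bf Step 1.} The derivative of $h$ along the orbits has a positive lower bound on $K\cap W$, and this bound is unaffected by our changes. Hence there is a constant $c$, valid after all of them, such that $\int_\gamma|u|\,dt\le c$ for every segment $\gamma\subset W$.

Apply Lemma~\ref{shrink}\eqref{s1} with a radius $\rho_1$ satisfying $3c|\Sigma_{\rho_1}|<\epsilon$, and obtain $W_1,\Omega_1,e_1$. Every level of $h$ in $W_1$ has flux $|\Sigma_{\rho_1}|$, so the same lower bound gives $\int_{W_1}|u|\,\omega\le c|\Sigma_{\rho_1}|$. Outside $W_1$, the map $e_1$ carries $u\,dt$ to $\tilde u\,dt$ for a Riemann integrable function $\tilde u$ on $X$ vanishing on $\Omega_1$. The integral of $\tilde u$ is $\int_{S^n\setminus W_1}u\,\omega$.

Suppose that we shrink once more, to any $W_2\subset W_1$, with corresponding $\Omega_2,e_2$. Let $\gamma$ be a segment outside $\Int W_2$ whose image in $X$ has duration $L$. By unique ergodicity, this image meets $\Omega_1$ in $(|\Sigma_{\rho_1}|+o(1))L$ fibers, each of which contributes at most $c$ to $\int_\gamma|u|\,dt$. Applying unique ergodicity to $\tilde u$ as well, we find $L_0>2c/\epsilon$, independent of the second shrinking, such that
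\begin{equation}\label{equid}
\left|\frac1L\int_\gamma u\,dt-\int u\,\omega\right|<\epsilon\qquad\text{if }L\ge L_0 .
\end{equation}

{\bf Step 2.} By Lemma~\ref{bigcolumn}, there is a column in $X$ of constant height $L>\max\{L_0,k\}$ and volume greater than $1-\epsilon$, which has its ends in $e(V_k\setminus W)$ and misses the fibers of $\Omega$ through $\Gamma$. Make the second shrinking with so small a radius that $\Omega_2$ misses this column, and that an orbit leaving $\Omega_2$ needs time at least $L_0$ to return to it. Let $Q_k$ be the preimage of the column under $e_2$. Its ends lie in $V_k$, we have $1-\epsilon<L|Q_k|\le1$, and its fibers satisfy \eqref{equid}.

{\bf Step 3.} Choose an open set $V_{k+1}\supset Z$, within distance $1/k$ of $Z$ and with closure in $V_k\cap\Int W_2$. Take it so small that every segment in $W_2$ with both endpoints in $\overline{V_{k+1}}$ stays in $V_k\cap\{|h|<1/2\}$. This is possible because $h$ is small near $Z$, whereas it changes by a definite amount along a segment going from near $Z$ to $K$. Apply Lemma~\ref{shrink}\eqref{s2} to $W_2$ and $V_{k+1}$, making the change in $\{|h|>1/2\}$. This defines the next plug and $\iota_{k+1}$. The column $Q_k$ is never changed again.

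Let $\gamma$ be a segment for $\iota_{k+1}$ with endpoints in $\overline{V_{k+1}}$. If it stays in $W_2$, then $u$ vanishes on it. Otherwise it consists of $q\ge1$ excursions outside $W_2$ and $q+1$ segments in $W_2$. If $\int u\,\omega\le-2\epsilon$, then \eqref{equid} gives
\begin{equation}\label{cert}
\int_\gamma u\,dt\le-qL_0\epsilon+(q+1)c\le0 .
\end{equation}

The forms $\iota_k$ are eventually constant on each compact subset of $M$. Their limit $\iota$ is a nowhere vanishing flux form on $M$. Since $\varphi$ is minimal, every half-orbit of $\iota_k$ meets an end of the $k$-th plug or accumulates on a zero. In either case it meets $V_k$, and (U1) follows. For (U2), take $C=S^n\setminus V_{k+1}$ with $k$ large, and apply \eqref{cert} to the components of the intersection of a segment with $C$. The columns $Q_k$ give (U3).
\end{proof}

\section{Smooth models}

In this section, $(Y,\nu,T)$ is a system and $M$ is a connected, non-compact manifold of dimension $n\ge3$ which carries a uniform flux form. We fix a complete Riemannian metric on $M$.

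Suppose that a flux form and a volume form generate a complete flow $\varphi$. In a column $P$ with bottom $D$, we write $(z,t)$ for the point $\varphi_tz$, where $z\in D$ and $0\le t\le\ell(z)$. We call $\ell$ the {\em height} of $P$. The {\em trunk} of $P$ is
\[
P^\circ=\{(z,t)\mid4\le t\le\ell(z)-4\}.
\]
A {\em track} of $P$ is a set $\{(z,s+i)\in P^\circ\mid i\in\Z\}$. It is a section of an orbit of $\varphi_1$.

\begin{definition}
Let $K^0\subset M$ be compact, let $Y^0\subset Y$ have finite measure, and let $0<\epsilon\le1$. A {\em $(K^0,Y^0,\epsilon)$-approximation} consists of
\begin{itemize}
\item a uniform flux form $\iota$ and a volume form $\omega$ generating a complete flow $\varphi$, with time-one map $f$;
\item a column $P$ with bottom $D$ and height $\ell\ge10$, and a compact set $K\supset K^0$;
\item a set $B\subset Y$ of finite positive measure and an isomorphism $\psi:B\to D\times(0,1)$ for the normalized measures;
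\item numbers $p>0$ and $0<\theta<1/10$.
\end{itemize}
Put $K^+=\varphi_{[-1,1]}K$. For $B_1\subset B$, let $\hat B_1$ be the set of points $T^iy$ with $y\in B_1$, $\psi(y)=(z,s)$ and $(z,s+i)\in P^\circ$. We require the following.
\begin{enumerate}
\item[(A1)] $K\cap P=P^\circ$, and $K^+$ misses the ends of $P$.
\item[(A2)] $\omega(K^+\setminus P)<\min\{\epsilon,\theta p|P|\}$.
\item[(A3)] $r_B(y)\ge\ell(z)+p+2$ whenever $\psi(y)=(z,s)$.
\item[(A4)] Every track of $P$ has at most $\epsilon/(\theta|P|)$ points in $K^0$.
\item[(A5)] If $B_1\subset B$ and $\nu(B_1)\ge(1-3\theta)\nu(B)$, then $\nu(Y^0\setminus\hat B_1)<\epsilon$.
\end{enumerate}
\end{definition}

By (A3), the formula $\psi(T^iy)=(z,s+i)$ defines a bijection $\psi:\hat B\to P^\circ$. It carries $\nu$ to $\sigma\omega$, where $\sigma=\nu(B)/|P|$. It satisfies $\psi(Ty)=f\psi(y)$ whenever $y,Ty\in\hat B$.

The set $K$ is where $f$ and $\omega$ are final. Between two crossings of $P$, an orbit may spend time in $K$, and this time can no longer be changed. The spare time $p$ in (A3) absorbs it when it is short. When it is long, we skip some returns of $T$ to $B$. Condition (A2) makes the proportion of skipped returns at most about $\theta$, and (A4) and (A5) make this loss harmless.

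\begin{lemma}\label{step}
Let a $(K^0,Y^0,\epsilon)$-approximation be given. Let $K^*\subset M$ be compact, let $Y^1\subset Y$ have finite measure, and let $0<\epsilon',\delta\le1$. Let finitely many continuous functions $u$ supported in $K^0$ be given. Then there is a $(K,Y^1,\epsilon')$-approximation, whose data we denote with primes, with the following properties.
\begin{enumerate}[\rm(i)]
\item\label{p1} $K'\supset K^*$ and $\sigma'\le\sigma$. On $K$ we have $\omega'=\omega$ and $(f')^{\pm1}=f^{\pm1}$.
\item\label{p2} Outside a set of measure less than $\epsilon$, every $y\in Y^0$ lies in $\hat B\cap\hat B'$ and satisfies $\dist(\psi y,\psi'y)<\delta$.
\item\label{p3} For every given $u$ and every track $\tau$ of $P'$,
\[
\Bigl|\,|P'|\sum_{x\in\tau}u(x)-\int u\,\omega\Bigr|\le(2n+3)\epsilon\|u\|_\infty .
\]
\item\label{p4} There is a compact set $C$ with $K\subset C\subset K'$ such that every maximal section of an $f'$-orbit in $C$ meets $K$ in some number $q$ of tracks of $P$ and at most $q\epsilon/|P|$ other points.
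\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\|u\|_\infty=1$. Put $\bar\ell=\max\ell$, and let $S$ be the transformation induced by $T$ on $B$.

{\bf Step 1: Choice of a column.} Let $U(z,s)$ be the sum of $u$ over the track determined by $(z,s)\in D\times[0,1]$. This is a continuous function with mean $\bar U=|P|^{-1}\int_Pu\,\omega$. By (A4),
\begin{equation}\label{Ubound}
|U|\le\epsilon/(\theta|P|).
\end{equation}
Divide $D\times(0,1)$ by a grid into open boxes $\Delta\times J$, which we call {\em labels}. Take the grid so fine that $\ell$ oscillates by less than $1/2$ on each $\Delta$, each $U$ oscillates by less than $\epsilon/(4|P|)$ on each label, and $f^i(\Delta\times J)$ has diameter less than $\delta$ for $0\le i\le\bar\ell$. Let $U_\lambda$ be the mean of $U$ on the label $\lambda$.

Choose $0<\theta'\le\theta/2$ so small that $\theta'(2|P|\bar\ell+1)\le\epsilon'$ and that
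\begin{equation}\label{abscont}
\nu\bigl(Y^1\cap\{T^iy\mid y\in B_1,\ 0\le i<r_B(y)\}\bigr)<\epsilon'
\end{equation}
for all $B_1\subset B$ with $\nu(B_1)\le5\theta'\nu(B)$. Then fix $\eta>0$, sufficiently small in terms of all the data so far.

By (A2), there is a function $v\ge0$ in $C_c(M)$ with $\int v\,\omega<\min\{\epsilon,\theta p|P|\}$, such that $v\ge1$ on $K^+\setminus P$ and $v>\bar\ell$ on $\partial D\times[0,1]$. Choose cubes $D_1\subset D_2\subset D_3\subset D$, each in the interior of the next, with $|D_1|>(1-\eta)|P|$ and $v\ge\bar\ell$ on $(D\setminus D_1)\times[0,1]$.

Apply (U2) to a continuous majorant of $v-(\epsilon/|P|)\mathbf 1_{D\times[0,1]}$ with negative integral. We obtain a compact set $C\supset P\cup K^+$ such that
\begin{equation}\label{Cineq}
\int_\gamma v\,dt\le q\epsilon/|P|
\end{equation}
for every segment $\gamma$ which has its endpoints outside $C$ and crosses $P$ exactly $q$ times.

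Put $K_1=C\cup K^*$. Apply (U3) to $v$ and to continuous approximations of the relevant indicator functions. We obtain a column $Q$, with bottom $E$ and with ends outside $\varphi_{[-6,6]}K_1$, for which $N:=|P|/|Q|$ is as large as we wish and the following hold.
\begin{enumerate}
\item[(a)] Every fiber of $Q$ crosses $P$ at most $(1+\eta)N$ times, and at least $(1-\eta)N$ times through $D_1$.
\item[(b)] $\int_\gamma v\,dt<\min\{\epsilon/|Q|,\theta pN\}$ for every fiber $\gamma$ of $Q$.
\item[(c)] $\bar\ell\,\omega\bigl((\varphi_{[-1,1]}K_1)\setminus Q\bigr)<\min\{\epsilon',\theta'^2|P|\}$.
\end{enumerate}
Put
\[
N^+=\lceil(1+2\theta)N\rceil,\qquad p'=\theta'N,\qquad N^*=N^++\lceil p'\rceil .
\]

The {\em name} of $y\in B$ is the sequence $(\lambda_i,r_i)_{0\le i<N^*}$, where $\lambda_i$ is the label containing $\psi(S^iy)$ and $r_i=r_B(S^iy)$. We identify a name with the set of points having it. If $N$ is large, Birkhoff's theorem gives finitely many names of positive measure, called {\em good}, whose union $G$ satisfies
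\begin{equation}\label{Gsize}
\nu(G)/\nu(B)>|D_3|/|P|>1-\eta ,
\end{equation}
and each of which satisfies, for every $U$ and every interval $I\subset[0,N^*)$,
\begin{equation}\label{typical}
\Bigl|\sum_{i\in I}(U_{\lambda_i}-\bar U)\Bigr|\le\eta N .
\end{equation}

{\bf Step 2: Names and tiles.} Identify $E$ with $[0,1]^{n-1}$, and divide it by a fine grid into {\em cells}. Let $c$ be a cell, and suppose that the fiber over its center meets $D_2$ exactly $N_c$ times. By compactness, the following holds for all cells once the grid is fine enough. As $z$ ranges over $c$ and the adjacent cells, these $N_c$ points continue smoothly to points where the fiber over $z$ meets $\Int D_3$, and the continuations include every point where that fiber meets $D_1$. We call the continuations the {\em sheets} of $c$, and number them $1,\dots,N_c$ in the order of time. By (a), $|N_c-N|\le\eta N$.

The sheets cut each fiber over $c$ into {\em pieces}, numbered $0,\dots,N_c$. Let $v_j$ be the integral of $v$ over the $j$-th piece of the central fiber. With a fine grid, the integral over the $j$-th piece of any fiber over $c$ is less than $v_j+1$. Define
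\[
i_0=0,\qquad i_{j+1}=i_j+1+\lfloor v_j/p\rfloor\qquad(0\le j\le N_c).
\]
By (b), this sequence skips at most $\theta N$ integers, so $i_{N_c+1}<N^+$. Call it the {\em pattern} of $c$.

The number of possible patterns and the list of good names do not depend on the grid. Among the cells with a given pattern, distribute the good names so that each name $a$ receives the proportion $\nu(a)/\nu(G)$ of their flux. This can be done with an absolute error which tends to zero with the mesh.

In the interior of each cell, choose a closed concentric cube, its {\em core}. Choose also $0<\kappa<1/4$. Both $\kappa$ and the flux outside the cores are taken as small as will be needed in Steps 5 and 6.

In the coordinates of $Q$, put
\[
\pi(z,t)=z+\beta t\,(1,\dots,1)\in\R^{n-1},
\]
where $\beta>0$ is small. Extend the outer cells outward, so that the interior walls of the grid divide all of $\R^{n-1}$. The {\em $j$-th tile} of $c$ is the part of its $j$-th sheet which $\pi$ sends into $c$ at distance at least $\beta$ from the walls. For small $\beta$, the tiles are disjoint cubes in $D_3$, and every tile of $c$ meets all fibers over a neighborhood of the core of $c$. As $\beta\to0$, the flux of a tile of $c$ tends to that of $c$.

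The shear $\pi$ has the following purpose. Along any fiber of $Q$, the image under $\pi$ crosses at most one wall in each coordinate direction. Hence it visits at most $n$ cells, each during an interval of time. Successive crossings of $P$ begin at least $10$ units of time apart, so at most $n-1$ of them begin at points sent to within $\beta$ of a wall.

If $c$ has the name $(\lambda_i,r_i)_i$, give its $j$-th tile the label $\lambda_{i_j}$. We claim that for every label $\Delta\times J$,
\begin{equation}\label{fit}
\text{the tiles with this label have total flux less than }|\Delta|\,|J|.
\end{equation}
Indeed, $S$ preserves $\nu$. So for each $i$, the proportion of $G$ on which $\lambda_i=\Delta\times J$ is at most $|\Delta||J|\nu(B)/(|P|\nu(G))$. Sum over the patterns and over $j$, and recall that all tiles together have flux at most $|D_3|$. Up to errors tending to zero with the mesh and with $\beta$, the total in \eqref{fit} is at most $|\Delta||J|\,|D_3|\nu(B)/(|P|\nu(G))$. The claim follows from \eqref{Gsize}.

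{\bf Step 3: Moving the tiles.} By \eqref{fit} and Lemma~\ref{moser}\eqref{m4}, a flux-preserving deformation $g$ of $D$ carries every tile with label $\Delta\times J$ into $\Delta$. Insert $g$ in the part $\{0\le t\le1\}$ of $P$, and undo it by the reversed isotopy in $\{\ell-1\le t\le\ell\}$. Use $t$ and $t-\ell$, respectively, as vertical coordinates, and keep $\omega$.

An orbit entering $P$ at $z$ is now at $(gz,t)$ after time $t\in[1,\ell(gz)-1]$. It leaves $P$ at the same point as before, after time $\ell(gz)$. By (A1), nothing has changed on $K^+$. The new flux form is the image of $\iota$ under a diffeomorphism $H_1$ supported in $P$, so it is uniform. It has the column $Q_1=H_1Q$ with bottom $E$.

{\bf Step 4: Changing time.} Let $F$ be the union of $P$, $K^+$, and the first and last five units of time of the fibers of $Q_1$. Let $c$ be a cell with name $(\lambda_i,r_i)_i$. On the fibers over its core, we want the $j$-th piece to last
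\[
\sum_{i_j\le i<i_{j+1}}r_i\quad(j<N_c),\qquad\text{or}\qquad\sum_{i_j\le i<N^+}r_i\quad(j=N_c).
\]

We check that these durations exceed the time spent in $F$, on all fibers near the core. Let $0<j<N_c$. The piece begins with a crossing of $P$ which lasts $\ell(z')$, where $z'$ lies in the first factor of $\lambda_{i_j}$. Every other crossing in the piece enters through $D\setminus D_1$ and lasts at most $\bar\ell$. By the choice of $v$, the piece spends less than $\ell(z')+v_j+1$ in $F$. By (A3), the desired duration is at least
\[
\ell(z')-\tfrac12+p+2+p\lfloor v_j/p\rfloor>\ell(z')+v_j+1 .
\]
The first and the last piece each spend five more units of time in $F$. These are covered by $r_0$ and $r_{N^+-1}$, respectively, both of which are at least $p+12$.

Each piece has a stretch outside $F$, immediately after its first crossing of $P$, or, for $j=0$, at its end. Speed up the flow outside a small neighborhood of $F$ until every piece is shorter than desired. Then slow it down in these stretches to obtain the exact durations. Do this over disjoint neighborhoods of the cores in $\Int E$, and return to the old time element outside the cores by convex interpolation.

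We obtain a volume form $\omega'$ which equals $\omega$ on $F$ and outside $Q_1$. Over the core of $c$, the $j$-th sheet is now reached at time $\sum_{i<i_j}r_i$, and the height of the column is $\sum_{i<N^+}r_i$. The new height $\ell'$ is everywhere bounded by a number $L$ depending only on $P$, $Q$ and the list of good names. In particular, $L$ does not depend on the cores or on $\kappa$.

{\bf Step 5: Moving the phases.} The orbits of the present time-one map in $Q_1$ are parametrized by $(z,s)\in E\times\R/\Z$. When such an orbit crosses $P$, its points in $P^\circ$ have a common coordinate $t$ modulo one, which we call the {\em phase} of the crossing. At a given tile, the phase is $s$ minus a smooth function of $z$.

Choose a smooth function $\chi:D\to(0,\kappa/2)$ which is constant on the image under $g$ of each tile. The space $E\times\R/\Z$ has dimension $n$. So for a generic choice of the constants, no orbit has phase $\chi$ at more than $n$ tiles. By compactness, there is $0<\delta_1<\kappa/2$ such that no orbit has phase within $\delta_1$ of $\chi$ at more than $n$ tiles.

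Fix $\Delta$, and consider the region
\[
O_\Delta=\{(z,t)\mid z\in\Delta,\ \chi(z)<t<\chi(z)+1\}.
\]
For every tile $\zeta$ with label $\Delta\times J$, it contains the cube $g\zeta\times[\chi+\delta_1,\chi+1-\delta_1]$. If $\kappa$ is small, then by \eqref{fit} and Lemma~\ref{moser}\eqref{m4}, a volume-preserving deformation of $O_\Delta$ carries each such cube into $\Delta\times(J\setminus[0,\kappa])$. Choose an integer $m_\Delta$ with $\ell-3\le m_\Delta\le\ell-5/4$ on $\Delta$. Copy the deformation onto the translates of $O_\Delta$ by $1,\dots,m_\Delta-1$ in the coordinate $t$. These copies, for all $\Delta$, define a diffeomorphism $H_2$ which is supported in $P$ and preserves $\omega'$.

Let $\iota'$ be the image under $H_2$ of the flux form of Step 3. It is uniform. Let $\varphi'$ be the flow of $(\iota',\omega')$, which is complete because all changes had compact support. Put
\[
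P'=H_2Q_1,\qquad K'=K_1\cup(P')^\circ .
\]
The column $P'$ has bottom $E$ and height $\ell'$, and $|P'|=|Q|$. The map $H_2$ commutes with the unit translations at the points of $P^\circ$. Hence $(f')^{\pm1}=f^{\pm1}$ on $K$, and an $f'$-orbit meets $P^\circ$ in a track of $P$ at each crossing. Suppose that a crossing enters through a tile with label $\lambda$, with phase not within $\delta_1$ of $\chi$. Then its track is determined by a point of $\lambda$. We call such a crossing {\em controlled}.

{\bf Step 6: The new tower in $Y$.} Put $\sigma'=(1-3\eta)\nu(B)/(N^*|Q|)$, so that $\sigma'\le\sigma$. For a good name $a$, let $E_a$ be the product of $[\kappa,1-\kappa]$ with the union of the cores named $a$. Let $E_*$ be the rest of $E\times(0,1)$.

By the strong form of Rohlin's lemma, $S$ has a tower of height $N^*$ which covers more than the proportion $1-\eta$ of $B$, and whose base $B^*$ is independent of the good names. Since $(1-\eta)^2>1-3\eta$, the distribution of the names and \eqref{Gsize} give
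\begin{equation}\label{room}
\sigma'\omega'(E_a)<\nu(B^*\cap a)
\end{equation}
for a fine grid. The margin in this inequality does not depend on the cores or on $\kappa$.

If $\omega'(E_*)$ is small, aperiodicity gives a set $B_*\subset Y$ of measure $\sigma'\omega'(E_*)$ whose return time exceeds $L+p'+2$. Delete from $B^*$ its intersections with $T^iB_*$ for $|i|\le L+p'+2$. If $\omega'(E_*)$ is small enough, \eqref{room} remains true. Choose $B_a\subset B^*\cap a$ of measure $\sigma'\omega'(E_a)$, and put $B'=B_*\cup\bigcup_aB_a$. Let $\psi':B'\to E\times(0,1)$ be an isomorphism for the normalized measures which sends $B_a$ to $E_a$ and $B_*$ to $E_*$. We may assume that $\nu(B_*)<\eta\nu(B')$. Note that
\begin{equation}\label{Bsize}
\nu(B')=(1-3\eta)\nu(B)/N^* .
\end{equation}

We verify the conditions of the definition. The first and last five units of time of the fibers of $Q$ have not been changed, and its ends miss $\varphi_{[-6,6]}K_1$. This gives (A1), and it also shows that $(K')^+\setminus P'\subset\varphi_{[-1,1]}K_1$. Outside $P$, the columns $P'$ and $Q$ coincide. Inside $P$, we have
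\[
\omega(P\setminus P')\le\bar\ell\,|D\setminus Q|\le\bar\ell\,\omega(P\setminus Q).
\]
Since $\theta'p'|P'|=\theta'^2|P|$, condition (c) gives (A2). For $y\in B_a$, the first $N^+$ returns to $B$ take time exactly $\ell'$. At least $\lceil p'\rceil$ further returns, each taking time at least $12$, are needed to come back to $B^*$. Together with the choice of $B_*$, this gives (A3).

A point of $K\setminus P$ is followed by a unit of time in $K^+\setminus P$, where the flow is unchanged. Our changes have also not altered which segments outside $P$ make up an orbit. So the number of points of an $f'$-orbit in $K\setminus P$ along a fiber of $P'$ is bounded by the integral of $v$ along the corresponding fiber of $Q$. By (b),
\begin{equation}\label{offP}
\text{every track of $P'$ has at most $\epsilon/|Q|$ points in $K\setminus P$.}
\end{equation}
With (a), a track of $P'$ has at most $(2|P|\bar\ell+1)/|Q|$ points in $K$. This gives (A4).

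Finally, let $B_1\subset B'$ with $\nu(B_1)\ge(1-3\theta')\nu(B')$. By \eqref{Bsize}, the sets $S^i(B_1\setminus B_*)$ with $1\le i\le N^+-2$ cover all of $B$ except a proportion of at most $5\theta'$. The $T$-orbit of a point of these sets lies in $\hat B_1$, formed with the new data, until its next return to $B$. Hence \eqref{abscont} gives (A5).

{\bf Step 7: The four properties.} We have already proved \eqref{p1}. The argument for \eqref{offP}, with \eqref{Cineq} in place of (b), proves \eqref{p4}.

Let $y\in B_a$ and $\psi'(y)=(z,s)$, with $z$ in the core of $c$. By Step 4, the fiber over $z$ reaches the $j$-th sheet at the same integer time at which the $T$-orbit of $y$ reaches $S^{i_j}y$. The phase is $s\in[\kappa,1-\kappa]$, so this crossing is controlled. Its label is the one containing $\psi(S^{i_j}y)$. Let $B_1\subset B$ be the set of all these points $S^{i_j}y$. By the choice of the labels, $\dist(\psi,\psi')<\delta$ on $\hat B_1$, formed with the old data. By \eqref{Bsize},
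\[
\nu(B_1)\ge(1-\eta)^2(1-3\eta)\frac N{N^*}\,\nu(B)\ge(1-3\theta)\nu(B).
\]
Thus \eqref{p2} follows from (A5).

To prove \eqref{p3}, take any track of $P'$. Along the corresponding fiber of $Q$, the map $\pi$ visits at most $n$ cells. While it is in a cell $c$, the fiber meets those sheets of $c$ whose numbers form an interval $I_c$. Every crossing through $D_1$ is counted in this way. By (a) and Steps 2 and 5, all but $2\eta N+2n$ crossings of $P$ are controlled. A pattern skips at most $\theta N$ integers, so \eqref{typical} and \eqref{Ubound} give
\[
\Bigl|\sum_{j\in I_c}(U_{\lambda_{i_j}}-\bar U)\Bigr|\le\eta N+\theta N\frac{2\epsilon}{\theta|P|}=\eta N+\frac{2\epsilon}{|Q|}.
\]
At a controlled crossing with label $\lambda$, the sum of $u$ differs from $U_\lambda$ by less than $\epsilon/(4|P|)$. These differences add up to at most $\epsilon/(2|Q|)$. The uncontrolled crossings, the terms $\eta N$, and the difference between $N$ and the number of crossings contribute $O(\eta N+1)$, with a constant depending only on $n$ and $\bar\ell$. This is at most $\epsilon/(2|Q|)$, because $\eta$ is small and $N$ is large.

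Consequently, the sum of $u$ over the part of the track in $P$ differs from $N\bar U=|Q|^{-1}\int_Pu\,\omega$ by at most $(2n+1)\epsilon/|Q|$. By \eqref{offP}, the rest of the track contributes at most $\epsilon/|Q|$. By (A2), $\int_{M\setminus P}|u|\,\omega<\epsilon$. This proves \eqref{p3}.
\end{proof}

\begin{proposition}\label{model}
There are a volume form $\omega$ on $M$ and a strictly ergodic diffeomorphism $f$ of $M$ preserving $\omega$ such that $(M,\omega,f)$ is isomorphic to $(Y,\nu,T)$.
\end{proposition}

\begin{proof}
Choose a volume form for which the uniform flux form generates a complete flow. Take a thin column of height $10$, with trunk $K_0$, and a set $B_0$ of finite positive measure whose return time is at least $13$. With $p=1$, $\theta=1/20$ and any $\psi_0$, this is an $(\emptyset,\emptyset,1)$-approximation.

Let $\epsilon_k=2^{-k}$, and let $Y_k$ be sets of finite measure increasing to $Y$. By Lemma~\ref{step}, construct $(K_{k-1},Y_k,\epsilon_k)$-approximations, with data indexed by $k$, such that the interiors of the sets $K_k$ exhaust $M$. In passing from $k$ to $k+1$, use those of $u_1,\dots,u_k\in\U$ which are supported in $K_{k-1}$, and choose $\delta=\delta_k$ as follows. Identify $Y$ with an interval of $\R$. By Lusin's theorem, $\psi_k^{-1}$ is continuous on a compact set $F_k\subset P_k^\circ$ with $\nu(\hat B_k\setminus\psi_k^{-1}F_k)<\epsilon_k$. Take $\delta_k\le\delta_{k-1}/2$ so small that points of $F_k$ at distance at most $4\delta_k$ have preimages at distance less than $\epsilon_k$.

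By \eqref{p1}, the forms $\omega_k$ and the maps $f_k^{\pm1}$ are eventually constant on each compact set. Their limits are a volume form $\omega$ and a diffeomorphism $f$ preserving it. A half-orbit of $f$ in $K_k$ would be a half-orbit of $f_k$, which (U1) excludes.

Let $u\in\U$ with $\int u\,\omega<0$, and let $k$ be large. Let $C$ be the set given by \eqref{p4} in passing from $k$ to $k+1$. The maps $f$ and $f_{k+1}$ have the same maximal sections in $C$. By \eqref{p4}, and by \eqref{p3} for the preceding step, the sum of $u$ over such a section is at most
\[
\frac q{|P_k|}\Bigl(\int u\,\omega+\bigl((2n+3)\epsilon_{k-1}+\epsilon_k\bigr)\|u\|_\infty\Bigr)\le0 .
\]
By Lemma~\ref{criterion}, $f$ is strictly ergodic.

By \eqref{p2} and the Borel--Cantelli lemma, almost every $y$ satisfies
\[
y\in\hat B_k,\qquad\psi_ky\in F_k,\qquad\dist(\psi_ky,\psi_{k+1}y)<\delta_k
\]
for all large $k$. For such $y$, the limit $\psi y=\lim_k\psi_ky$ exists, and $\dist(\psi y,\psi_ky)\le2\delta_k$ for large $k$. If $\psi y=\psi y'$, the choice of $\delta_k$ gives $|y-y'|<\epsilon_k$ for all large $k$. Thus $\psi$ is injective on a set of full measure. The relation $\psi_k(Ty)=f_k\psi_k(y)$ passes to the limit, so $\psi\circ T=f\circ\psi$.

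For $u\ge0$ in $C_c(M)$, Fatou's lemma gives
\[
\int_Yu\circ\psi\,d\nu\le\liminf_k\int_{\hat B_k}u\circ\psi_k\,d\nu\le\sigma_0\int u\,\omega .
\]
Hence $\nu\circ\psi^{-1}$ is a nonzero $f$-invariant Radon measure, and so it is a positive multiple of $\omega$. After $\omega$ is rescaled, $\psi$ is an isomorphism.
\end{proof}

\begin{theorem}\label{main}
Let $(Y,\nu,T)$ be an ergodic, invertible, measure-preserving transformation of a non-atomic Lebesgue space of finite or infinite measure. Let $M$ be $\R^n$ with $n\ge4$, or $\T^n$ with one point removed and $n\ge3$. Let $\mu$ be a smooth volume form on $M$ with $\mu(M)=\nu(Y)$. Then there is a $C^\infty$ diffeomorphism $f$ of $M$ such that
\begin{enumerate}
\item every orbit of $f$ is dense;
\item the $f$-invariant Radon measures are exactly the multiples of $\mu$;
\item $(M,\mu,f)$ is isomorphic to $(Y,\nu,T)$.
\end{enumerate}
In particular, for $n\ge4$ one may take Lebesgue measure on $\R^n$ if $\nu(Y)=\infty$, and Lebesgue measure on $(0,1)^n$ if $\nu(Y)=1$.
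\end{theorem}

\begin{proof}
By Propositions~\ref{torus} and \ref{euclid}, $M$ carries a uniform flux form. Proposition~\ref{model} gives a strictly ergodic smooth model preserving a volume form $\omega$ with $\omega(M)=\nu(Y)$. By the theorem of R.~E.~Greene and K.~Shiohama \cite{GS}, two volume forms with the same total volume, finite or infinite, on a connected manifold with one end are related by a diffeomorphism. Conjugate the model by a diffeomorphism carrying $\omega$ to $\mu$.
\end{proof}

\end{document}
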